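\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Fp{\overline{\mathbb F}_p}
\newcommand\kk{\Bbbk}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cI{\mathcal I}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cZ{\mathcal Z}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Def{Def}

\begin{document}

\title{Irrational Seshadri constants\\ on abelian threefolds}
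\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Seshadri constants on abelian surfaces are always rational. We show that this fails in dimension three. We find abelian threefolds whose Seshadri function is the square root of an explicit quadratic form on an open subcone of the ample cone. On each of them, every real quadratic field is generated by the Seshadri constant of an ample line bundle.
\end{abstract}

\section*{Introduction}

Let $L$ be an ample line bundle on a complex abelian variety $X$. Its \emph{Seshadri constant} is the number
\[
 \eps(L)=\sup\{\,t\ge0 \mid f^*L-t\cE\text{ is nef}\,\},
\]
where $f:\widetilde X\to X$ is the blow-up of the origin and $\cE$ is the exceptional divisor. By homogeneity it measures the local positivity of $L$ at every point of $X$ (see \cite[Chapt.~5]{PAG}).

In dimension two these numbers are by now well understood. Bauer and Szemberg \cite{BSz98} proved that they are always rational, and Bauer \cite{Bau99} computed them in Picard number one. Bauer and Schulz \cite{BSchu} determined the whole \emph{Seshadri function} $L\mapsto\eps(L)$ on the self-product of an elliptic curve without complex multiplication, and found it to be piecewise linear. With real multiplication the linear pieces can be arranged as in the Cantor function \cite{BSchm}, and Schmidt \cite{Sch} gave an algorithm that covers all abelian surfaces. In dimension three the values for principal polarizations are known \cite{BSz01}. They are $1$, $\frac32$ and $\frac{12}7$, and so again rational.

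Whether a Seshadri constant can be irrational at all was open until this year. Laface and Ugaglia \cite{LU} found an example at a very general point of a rational surface (see also \cite{MMSZ}), following OpenAI's work on multi-point Seshadri constants (see \cite{OAI} and the account in \cite{Ito}). We show here that on abelian varieties rationality and piecewise linearity both fail in the smallest dimension in which they can.

The principally polarized abelian threefolds $(X,\Theta)$ that contain an elliptic curve $E$ of given degree $\Theta\cdot E=k$ form an irreducible four-dimensional family $\cZ_k$. We denote by $S\subset X$ the abelian surface complementary to $E$. On a very general member of $\cZ_k$ the classes of $\Theta$ and $S$ span the N\'eron-Severi space.

\begin{introtheorem}\label{main}
Let $k=2p^2$, where $p$ is a sufficiently large prime, and let $X$ be a very general member of $\cZ_k$. Let $L=\cO_X(a\Theta+bS)$, where $a$ and $b$ are positive integers with
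\[
 \frac{61}{72}\le\frac{kb}{a}\le\frac{13}{8}.
\]
Then
\[
 \eps(L)=\sqrt{3a^2+2kab}.
\]
\end{introtheorem}

For instance, $\eps(k\Theta+S)=k\sqrt5$. More generally, $\eps(L)^2/a^2$ takes every rational value between $(\frac{13}6)^2$ and $(\frac52)^2$. So every real quadratic field is generated by a Seshadri constant on the single threefold $X$, and the nef cone of $\widetilde X$ has a circular part in its boundary.

The threefold $X$ is the Jacobian of a plane quartic $C$, and the number in Theorem~\ref{main} is the upper bound imposed by the difference surface $C-C$, which has a point of multiplicity four. The main task is to show that no curve on this surface imposes a smaller bound. This is the content of our second result. On $C\times C$ let $F$ be the sum of the fiber classes of the two projections, let $\Delta$ be the diagonal, and let $B$ be the pull-back of $\frac1kS$ under the difference map.

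\begin{introtheorem}\label{square}
Let $p$ be any odd prime. A very general member of $\cZ_{2p^2}$ is the Jacobian of a smooth plane quartic $C$, and on $C\times C$ the class
\[
 \xi_w=2F+\tfrac12(w^2-3)B-(w-1)\Delta ,
\]
which has self-intersection zero, is nef for all real $w\in[\frac{13}6,\frac52]\cup[4,8]$.
\end{introtheorem}

The proof goes through characteristic $p$. We let the curve $C$, which covers an elliptic curve with degree $2p^2$, reduce to a curve that covers one with degree two. The graph of the resulting involution does not lift to characteristic zero, and the obstruction defines an affine line bundle over this graph. Nefness of $\xi_w$ then follows from a multiplicity estimate on the affine bundle. The estimate requires the obstruction class to be general, and Serre-Tate theory shows that this can be arranged when the reduction has $p$-rank two.

For the estimate itself we adapt an idea of \cite{OAI} (see also \cite{Bru,Ito}), namely to tune a continuous parameter of a degeneration to the class in question until B\'ezout's theorem becomes sharp. Obstructed curves on a special fiber also play a role in \cite{LU}. The use of the difference surface to bound Seshadri constants of Jacobians is due to Lazarsfeld \cite{Laz96}. Our argument gives no explicit lower bound for $p$ in Theorem~\ref{main}, and it does not address simple abelian threefolds.

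Section~\ref{sec:prelim} collects the facts about the difference surface that we need. The multiplicity estimate is proved in Sect.~\ref{sec:affine}. In Sect.~\ref{sec:lift} we lift to characteristic zero and obtain Theorem~\ref{square}. Section~\ref{sec:function} treats the curves outside the difference surface and completes the proof of Theorem~\ref{main}. Two elementary lemmas on lattices are given in the appendix.

\paragraph*{\it Convention.}
The ground field is $\C$ unless another one is specified. We write $\equiv$ for numerical equivalence, and we use the same symbol for a class on $X$ and for its pull-back to $\widetilde X$.

\section{The difference surface}\label{sec:prelim}

We will use two general facts. If $V\subset X$ is an irreducible surface through the origin, then
\begin{equation}\label{upper}
 \eps(L)\le\sqrt{\frac{L^2\cdot V}{\mult_0V}}
\end{equation}
(see \cite[5.1.9]{PAG}). And if a $\Q$-line bundle on a projective family with irreducible base is nef on one fiber, then it is nef on a very general fiber (see \cite[1.4.14]{PAG}).

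Let now $(X,\Theta)$ be the Jacobian of a smooth plane quartic $C$. The difference map
\[
 d:C\times C\longrightarrow X,\qquad (x,y)\longmapsto x-y,
\]
is birational onto a surface $V\equiv2\Theta$, and $d^*\Theta\equiv2F+\Delta$. The scheme-theoretic preimage of the origin is $\Delta$. So $d$ lifts to a morphism onto the strict transform $\widetilde V\subset\widetilde X$, under which $\cE$ pulls back to $\Delta$, and $\mult_0V=-\Delta^2=4$ (see \cite{Laz96}). Thus
\begin{equation}\label{classV}
 \widetilde V\equiv2\Theta-4\cE .
\end{equation}
By \cite{BSz01}, every such Jacobian has
\begin{equation}\label{twelve}
 \eps(\Theta)=\tfrac{12}7 .
\end{equation}

\begin{lemma}\label{divisors}
Every irreducible surface $D\equiv n\Theta$ in $X$ satisfies $\mult_0D\le2n$.
\end{lemma}

\begin{proof}
For $D=V$ we have equality. Otherwise $\widetilde D\cdot\widetilde V$ is an effective cycle, and \eqref{twelve} gives
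$0\le\widetilde D\cdot\widetilde V\cdot(\Theta-\frac{12}7\cE)=12n-\frac{48}7\mult_0D$.
\end{proof}

In the rest of this section the ground field may be any algebraically closed field of characteristic $\ne2$. Suppose that $X$ contains an elliptic curve $E$ of degree $k$, and let $\Pi\in\End(X)\otimes\Q$ be the projection onto $E$ along the complementary surface $S$. Then $\Pi^*\Theta\equiv\frac1kS$, and this class has degree one on $C$. With $B=d^*\Pi^*\Theta$ we therefore have
\[
 F^2=F\cdot\Delta=F\cdot B=2,\qquad \Delta^2=-4,\qquad B^2=B\cdot\Delta=0 .
\]
For a real number $w$ put
\[
 L_w=\Theta+\tfrac12(w^2-3)\,\Pi^*\Theta .
\]
Then $\xi_w=d^*L_w-w\Delta$, and one computes
\begin{equation}\label{numbers}
 (d^*L_w)^2=4w^2,\qquad \xi_w^2=0,\qquad \xi_w\cdot F=w^2-2w+3>0 .
\end{equation}

The classes $F$, $\Delta$ and $B$ are pulled back from the symmetric square $C^{(2)}$. This surface is isomorphic to $\Theta$ and carries the involution $\iota:D\mapsto K_C-D$, which therefore acts on symmetric classes and preserves nefness. As $\iota$ is induced by $-1$ on the Jacobian, it fixes the pull-backs of $\Theta$ and $\Pi^*\Theta$ under the sum map. By the parallelogram law these are $4F-\Delta$ and $2F-B$. Moreover, the translate of $\Theta$ by $x-y$ cuts out on $C^{(2)}$ the two curves $x+C$ and $\iota(y+C)$, so that $F+\iota F=4F-\Delta$. We find
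\[
 \iota F=3F-\Delta,\qquad \iota\Delta=8F-3\Delta,\qquad \iota B=4F-2\Delta+B .
\]
Substituting these in $\xi_w$ yields:

\begin{lemma}\label{involution}
For $w\ne2$ one has $\iota\xi_w=(w-2)^2\xi_m$, where $m=\frac{2w-3}{w-2}$. In particular, if $\xi_m$ is nef for all $m\in[4,8]$, then $\xi_w$ is nef for all $w\in[\frac{13}6,\frac52]$. \qed
\end{lemma}

Suppose finally that $C$ is \emph{bielliptic}, that is, it has an involution $\sigma$ with elliptic quotient $E$. Then $E$ is contained in $X$ with degree two, and $\Pi=\frac12(1+\sigma)$. Let $R\subset C\times C$ be the graph of $\sigma$. The difference map $C\times C\to E$ has the fiber $\Delta+R$ over the origin. Hence $R\equiv2B-\Delta$, and
\begin{equation}\label{degrees}
 d^*L_m\cdot\Delta=0,\qquad d^*L_m\cdot R=8 .
\end{equation}

\begin{lemma}\label{orderR}
Let $C$ be a bielliptic plane quartic. An effective divisor in the class $n\,d^*L_m$ contains $R$ with multiplicity at most $\frac14m^2n$.
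\end{lemma}

\begin{proof}
The class $B$ is nef, and hence so is $\iota B$. The automorphism $1\times\sigma$ fixes $F$ and $B$ and takes $\Delta$ to $R$. It therefore takes $\iota B$ to the nef class $\Phi=4F+2\Delta-3B$. The assertion follows from $\Phi\cdot R=16$ and $\Phi\cdot d^*L_m=4m^2$.
\end{proof}

\section{Affine bundles on bielliptic curves}\label{sec:affine}

Let $(C,\sigma)$ be a bielliptic curve of genus three in characteristic $\ne2$, and let $r_1,\dots,r_4$ be the fixed points of $\sigma$. Contraction with an invariant differential identifies $T_C$ equivariantly with $\cO_C(-\sum r_i)$. We write $H^+$ and $H^-$ for the invariant and the anti-invariant part of
\[
 H^1(C,T_C)=H^1\big(C,\cO_C(-\textstyle\sum r_i)\big).
\]
Their dimensions are four and two.

A class $\kappa$ in this group defines an affine line bundle $W_\kappa\to C$ whose local fiber coordinates $y$ differ by regular functions vanishing at the $r_i$. So $W_\kappa$ has four \emph{marked points}, given by $y=0$ over the $r_i$. A section on $W_\kappa$ of a line bundle pulled back from $C$ is locally a polynomial in $y$, and its degree in $y$ is well defined. Up to isomorphism, all of this is unchanged when $\kappa$ is multiplied by a non-zero scalar.

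The aim of this section is the following estimate.

\begin{proposition}\label{estimate}
Let $p$ be an odd prime and $m$ a rational number with $4<m<8$. Over some uncountable algebraically closed field $\kk$ of characteristic $p$ there is a bielliptic smooth plane quartic $(C,\sigma)$ with the following properties.
\begin{itemize}
\item[\rm(i)] The curve $C$ has $p$-rank two, and $C/\sigma$ is ordinary.
\item[\rm(ii)] For all $\kappa\in H^-$ outside a countable union of lines the following holds. Let $n\ge1$, and let $G$ be a non-zero section on $W_\kappa$ of a line bundle of degree $8n$ on $C$, with $\deg_yG\le\frac14m^2n$. If $G$ has multiplicity at least $\mu$ at all four marked points, then
\[
 \mu\le mn+\tfrac3{16}m .
\]
\end{itemize}
\end{proposition}

The degeneration that we use depends on $m$ through the two numbers
\[
 s=\frac8m-1,\qquad s'=1-\frac{8(m-4)}{m^2}.
\]
They satisfy
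\[
 0<s<s'<1,\qquad s+s'=\frac{32}{m^2}.
\]
Let $\Gamma$ be a smooth projective curve with two distinct points $o$ and $o'$. For a non-zero polynomial $G=\sum G_iy^i$ over the function field of $\Gamma$ we put
\[
 \nu_\pm(G)=\min_i\,(\ord_oG_i\pm si)+\min_i\,(\ord_{o'}G_i\pm s'i).
\]
Each of $\nu_+$ and $\nu_-$ is a sum of two valuations, and so is additive on products.

\begin{lemma}\label{bezout}
Let $h$ be a rational function on $\Gamma$ that is regular at $o$ and has a simple pole at $o'$. Let $G$ be a non-zero polynomial in $y-h$ whose coefficients are regular on $\Gamma^\circ=\Gamma\setminus\{o,o'\}$. Regard $G$ as a function on $\Gamma^\circ\times\mathbb A^1$ with fiber coordinate $y-h$, and suppose that it has multiplicity at least $\mu$ at two points of the section $y=h$. Then
\[
 \nu_-(G)\le-\frac{8\mu}m .
\]
\end{lemma}

\begin{proof}
Write $G=(y-h)^jG'$ with $G'(h)\ne0$. As $\nu_-(y-h)=-s-1=-8/m$, it is enough to prove the inequality for $G'$ and $\mu-j$. So we assume $G(h)\ne0$, and we let $l=\deg_yG$.

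The leading coefficient of $G$ is regular on $\Gamma^\circ$, so the sum of its orders at $o$ and $o'$ is at most zero. Hence
\begin{equation}\label{b1}
 \nu_-(G)\le-(s+s')\,l=-\frac{32\,l}{m^2}.
\end{equation}
The function $G(h)$ is regular on $\Gamma^\circ$ and has at least $2\mu$ zeros there. By the assumption on $h$, the sum of its orders at $o$ and $o'$ is at least $\nu_-(G)-(1-s')\,l$. Hence
\begin{equation}\label{b2}
 \nu_-(G)\le-2\mu+\frac{8(m-4)\,l}{m^2}.
\end{equation}
Adding $m-4$ times \eqref{b1} to four times \eqref{b2} gives $m\,\nu_-(G)\le-8\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{estimate}]
Let $\kk$ be the completion of an algebraic closure of $\Fp((T))$. We denote its valuation ring by $\kk^\circ$ and normalize its valuation by $v(T)=1$.

\smallskip
(1) \emph{The curve.}
Over $\Fp$ let $\Gamma_1=\mathbb P^1$, with coordinate $x$, and let $\Gamma_2$ be a supersingular elliptic curve. Glue the points $0$ and $\infty$ of $\Gamma_1$ to two distinct 2-torsion points of $\Gamma_2$, and call the resulting nodes $o$ and $o'$. Form a third node by identifying the points $1$ and $-1$ of $\Gamma_1$. This gives a stable curve of genus three. It has an involution $\sigma$ that acts as $x\mapsto-x$ on $\Gamma_1$ and as $-1$ on $\Gamma_2$.

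The involution fixes the smoothing parameters $q,q',t$ of the three nodes. So the universal $\sigma$-equivariant deformation has the base $\Fp[[q,q',t,\lambda]]$, where $\lambda$ is the modulus of $\Gamma_2$. The determinant of Frobenius on $H^1(\cO)$ is an element of this ring. For $q=q'=t=0$ it is a unit times the Hasse invariant of the deformed elliptic curve, which vanishes at $\lambda=0$ but not identically. Choose $q,q',t\in\kk$ with
\[
 v(q)=1/s,\qquad v(q')=1/s',\qquad v(t)=1 .
\]
By Weierstrass preparation there is a $\lambda\in\kk$ of positive valuation at which the determinant vanishes. We obtain a smooth non-ordinary curve $C$ over $\kk$ with an involution $\sigma$.

The involution has four fixed points. Two of them, $r_1$ and $r_2$, reduce to the third node, and the others, $r_3$ and $r_4$, reduce to the remaining 2-torsion points $\bar r_3,\bar r_4$ of $\Gamma_2$. So $C$ is bielliptic. The special fiber has $p$-rank two and its quotient has $p$-rank one, so semicontinuity of the $p$-rank gives (i).

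The two vertices of the dual graph are joined by edges of lengths $1/s$ and $1/s'$. A hyperelliptic involution would fix both vertices and act as $-1$ on the homology of the graph, so it would exchange these two edges. As $s\ne s'$, the curve $C$ is not hyperelliptic, and hence it is a plane quartic.

\smallskip
(2) \emph{The bundle.}
Fix a point $Q\in C$ that reduces to $o$. Every line bundle of degree $8n$ embeds in $\cO_C((8n+3)Q)$, so it suffices to prove the inequality in (ii) for sections of the latter. For given $n$ and $\mu$ the non-existence of such a section is a Zariski open condition on $\kappa$, invariant under scaling. It is therefore enough to find one $\kappa\in H^-$ for which the inequality holds for all $n$.

The points that reduce to the third node form an open annulus $U$. It has coordinates $\alpha,\beta$ with $\alpha\beta=t$ that are exchanged by $\sigma$. The points $r_1$ and $r_2$ are given by $\alpha=\sqrt t$ and $\alpha=-\sqrt t$, and they are the zeros of $\alpha-\beta$. The function
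\[
 g=\frac{\alpha+\sqrt t}{\alpha-\sqrt t}
\]
is anti-invariant, with a pole at $r_1$ and a zero at $r_2$. It reduces to the constants $1$ and $-1$ on the two branches of the node. We may assume that these branches are $x=1$ and $x=-1$, in this order. Let $z$ be an anti-invariant coordinate on the residue disc of $r_3$.

We define $W_\kappa$ by prescribing the fiber coordinates
\[
 y\ \text{ over }C\setminus\{r_1,r_3\},\qquad y-g\ \text{ at }r_1,\qquad y-T/z\ \text{ at }r_3 .
\]
As $g$ and $z$ are anti-invariant, $\kappa$ lies in $H^-$. A section as in (ii) is now a polynomial $G=\sum G_iy^i$. Its coefficients are rational functions on $C$ with poles only at $r_1$, $r_3$ and $Q$, the pole at $Q$ being of order at most $8n+3$.

\smallskip
(3) \emph{Reduction to $\Gamma_1$.}
Scale $G$ so that the least valuation of its coefficients along $\Gamma_1$ is zero, and let $G^{(1)}\in\Fp(x)[y]$ be its reduction. We claim that $G^{(1)}$ is regular for $x\ne0,\infty$ and has multiplicity at least $\mu$ at the points $(x,y)=(1,1)$ and $(-1,-1)$.

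Away from $x=\pm1$ regularity holds because the $G_i$ have no poles in the corresponding residue discs. On $U$ write $G=\sum H_i\,(y-g)^i$. The $H_i$ are analytic on $U$. For $i<\mu$ they vanish to order at least $\mu-i$ at $r_1$ and $r_2$, so $H_i/(\alpha-\beta)^{\mu-i}$ is analytic as well. The functions $g$ and $\alpha-\beta$ have valuation zero at both ends of $U$. So the $H_i$ and these quotients have non-negative valuation at both ends, and hence lie in $\kk^\circ[[\alpha,\beta]]/(\alpha\beta-t)$. The reduction of $H_i$ is therefore regular on both branches and vanishes there to order at least $\mu-i$. This proves the claim.

Let $l=\deg_yG$. We apply Lemma~\ref{bezout} with $h=x$ to the polynomial $y^lG^{(1)}(x,1/y)$, which has the same multiplicities at the two points. Its value under $\nu_-$ is $\nu_+(G^{(1)})-(s+s')\,l$. As $l\le\frac14m^2n$, we get
\begin{equation}\label{first}
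 \nu_+(G^{(1)})\le8n-\frac{8\mu}m .
\end{equation}

(4) \emph{Reduction to $\Gamma_2$.}
Write $G$ as a polynomial in $y'=y/T$, scale it so that the least valuation of its coefficients along $\Gamma_2$ is zero, and let $G^{(2)}\in\Fp(\Gamma_2)[y']$ be its reduction. We argue as in (3) on the residue discs of $r_3$ and $r_4$. It follows that $G^{(2)}$ is regular on the affine bundle over $\Gamma_2\setminus\{o,o'\}$ whose fiber coordinate is $y'-1/z$ at $\bar r_3$ and $y'$ elsewhere. It has multiplicity at least $\mu$ at the zeros of these coordinates over $\bar r_3$ and $\bar r_4$.

The points $o,o',\bar r_3,\bar r_4$ are the four 2-torsion points of $\Gamma_2$. So there is a function $h$ with divisor $o+\bar r_4-o'-\bar r_3$, and it is anti-invariant. Scale it so that $h-1/z$ is regular at $\bar r_3$. Being anti-invariant, $h-1/z$ then vanishes at $\bar r_3$. Thus $y'-h$ is a fiber coordinate over all of $\Gamma_2\setminus\{o,o'\}$, and it vanishes at both points of multiplicity at least $\mu$. Lemma~\ref{bezout} gives
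\begin{equation}\label{second}
 \nu_-(G^{(2)})\le-\frac{8\mu}m .
\end{equation}

(5) \emph{Comparison along the two edges.}
Identify the edge of the dual graph that belongs to $o$ with the interval $[0,1/s]$, starting at $\Gamma_1$. Let $v_u$ be the valuation of $\kk(C)$ at the point $u$ of this edge, and put
\[
 \varphi(u)=\min_i\,\big(v_u(G_i)+siu\big).
\]
So $y$ is given the valuation $0$ at $\Gamma_1$ and the valuation $1$ at $\Gamma_2$, as in (3) and (4). Define $\varphi$ in the same way on the edge of $o'$, with $s'$ in place of $s$.

We use the slope formula \cite[Theorem~5.15]{BPR}. It says that $u\mapsto v_u(G_i)$ is piecewise linear, that its outgoing slope at either end of the edge is the order at the node of the reduction of $G_i$, and that at an interior point its slope drops by the number of zeros minus the number of poles that retract to this point. It follows that the four outgoing slopes of $\varphi$ at the ends of the two edges add up to $\nu_+(G^{(1)})+\nu_-(G^{(2)})$.

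The only pole that retracts to the interior of one of the two edges is $Q$, at some point $u_0$. So $\varphi$ is concave on the second edge, and $\varphi(u)+(8n+3)\min(u,u_0)$ is concave on the first. The two outgoing slopes of a concave function on an interval have non-negative sum. Hence
\[
 \nu_+(G^{(1)})+\nu_-(G^{(2)})\ge-(8n+3).
\]
Together with \eqref{first} and \eqref{second} this gives $16\mu/m\le16n+3$, as required.
\end{proof}

\section{Lifting to characteristic zero}\label{sec:lift}

Let $\kk$ be an algebraically closed field of odd characteristic $p$. Let $\Lambda$ be the ring obtained from the Witt vectors of $\kk$ by adjoining a primitive $p^2$-th root of unity $\zeta$. It is a complete discrete valuation ring with uniformizer $\pi=\zeta-1$, and $p$ is a unit times $\pi^{p(p-1)}$. In particular $\Lambda/\pi^2$ is the ring of dual numbers over $\kk$. A lift $\cC$ of a curve $C$ to $\Lambda$ therefore has a Kodaira-Spencer class in $H^1(C,T_C)$, obtained by reducing modulo $\pi^2$.

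\begin{proposition}\label{lift}
Let $(C,\sigma)$ be a bielliptic smooth plane quartic over $\kk$ of $p$-rank two, such that $C/\sigma$ is ordinary. For all but two of the lines in $H^-$ there is a lift $\cC$ of $C$ to $\Lambda$ with the following properties.
\begin{itemize}
\item[\rm(i)] The anti-invariant part of the Kodaira-Spencer class of $\cC$ spans the given line.
\item[\rm(ii)] The projection $\Pi=\frac12(1+\sigma)$ lifts to a rational endomorphism of the Jacobian of $\cC$. On the generic fiber its image is an elliptic curve of degree $2p^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Def$ be the formal deformation space of $C$ over the Witt vectors. By the local Torelli theorem for non-hyperelliptic curves \cite{OS}, and since the genus is three, it is also the deformation space of the principally polarized Jacobian $X$. By the Serre-Tate theorem \cite[1.2.1]{Katz} it is then the deformation space of the principally polarized $p$-divisible group
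\[
 X[p^\infty]=E[p^\infty]\times S[p^\infty].
\]

(1) \emph{An extension parameter.}
Let $\cA$ be a deformation of this group. As $E$ is ordinary, $E[p^\infty]$ has a multiplicative subgroup of height one, and it lifts uniquely to a subgroup $\cM\subset\cA$. The polarization maps $\cA$ onto $\cM^\vee\cong\Q_p/\Z_p$. We obtain an exact sequence
\[
 0\longrightarrow\cG\longrightarrow\cA/\cM\longrightarrow\Q_p/\Z_p\longrightarrow0 ,
\]
in which $\cG=\cM^\perp/\cM$ is a principally polarized deformation of $S[p^\infty]$.

Over $\kk$ the sequence has a given splitting. It amounts to a sequence of points $b_0=0,b_1,b_2,\dots$ of the middle group with $pb_{j+1}=b_j$. Over an artinian base the kernel of reduction is killed by a power of $p$ (see \cite[1.1]{Katz}), so there is a unique sequence of lifts $\tilde b_j$ with $p\tilde b_{j+1}=\tilde b_j$. Then $\tau=\tilde b_0$ is a point of the formal group of $\cG$, and by construction
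\begin{equation}\label{split}
 p^j\text{ times the splitting lifts}\iff p^j\tau=0 .
\end{equation}
In that case $p^j$ times the projection onto $S[p^\infty]$ lifts to a homomorphism $\rho:\cA\to\cG$. Composing $\rho$ with its adjoint, we see that $p^{2j}(1-\Pi)$ lifts to $\cA$.

In particular, $\tau=0$ if and only if $\cA$ is a product of deformations of the two factors. These are the deformations to which $\sigma$ lifts, and their tangent space is $H^+$. The differential of $\tau$ therefore induces an injection
\begin{equation}\label{dtau}
 H^-\longrightarrow\Lie(S),
\end{equation}
which is bijective because both spaces have dimension two. Furthermore $H^+$ maps onto the first-order deformations of the polarized group $S[p^\infty]$. So the map from $\Def$ to the formally smooth space of pairs $(\cG,\tau)$ is surjective on tangent spaces, and hence formally smooth. Consequently every pair $(\cG,\tau)$ over $\Lambda$ comes from a lift of $C$.

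\smallskip
(2) \emph{Choice of the pair.}
The surface $S$ has $p$-rank one. So $S[p^\infty]$ is the orthogonal product of the $p$-divisible groups of an ordinary and a supersingular elliptic curve. Lift the first factor in any way. Its formal group is $\widehat{\mathbb G}_m$ and contains the point $\zeta$. The lifts of the second factor depend on one parameter $u$, and the polarization extends to each of them. In a suitable coordinate $Y$ on the universal lift, multiplication by $p$ has the form
\[
 [p](Y)=pY\gamma_0+uY^p\gamma_1+Y^{p^2}\gamma_2 ,
\]
where the $\gamma_i$ are power series in $u$ and $Y$, and $\gamma_1$ is a unit \cite{LT}. Let $c$ be any unit of $\Lambda$, and put $Y=c\pi$. The equation $[p](Y)=0$ then reads
\[
 u=-\gamma_1^{-1}\big(pY^{1-p}\gamma_0+Y^{p^2-p}\gamma_2\big).
\]
Both $pY^{1-p}$ and $Y^{p^2-p}$ are divisible by $\pi$. So the right hand side is a contraction of $\pi\Lambda$, and there is a solution $u$.

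This defines a lift $\cG$ together with a point $\tau=(\zeta,c\pi)$ of exact order $p^2$. Let $\cC$ be a corresponding lift of $C$. Modulo $\pi^2$ the point $\tau$ is the tangent vector $(1,\bar c)\in\Lie(S)$, where $\bar c\in\kk^*$ is arbitrary. In view of \eqref{dtau} this proves (i).

\smallskip
(3) \emph{The degree.}
By (1), the endomorphism $p^4(1+\sigma)$ lifts to $\cA$, and hence to the Jacobian of $\cC$. So $\Pi$ lifts. The degree of its image is the index, in the group of values, of the Weil pairing restricted to the Tate module of that elliptic curve. At the primes different from $p$ it can be read off on the special fiber, where the degree is two.

At $p$, the Tate module in question is saturated and contains $T_p\cM$. Its image in $T_p(\cA/\cM)$ is the saturation of the image of the homomorphism $\Q_p/\Z_p\to\cA/\cM$ that lifts $p^2$ times the splitting. As $p\tau\ne0$, this homomorphism is not divisible by $p$, by \eqref{split}. So its image on Tate modules is already saturated. Pairing with a generator of $T_p\cM$ is the projection onto $T_p(\Q_p/\Z_p)=\Z_p$, which maps this image onto $p^2\Z_p$. The degree is therefore $2p^2$.
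\end{proof}

We now combine the two propositions. Given a rational number $m$ with $4<m<8$, take $C$ as in Proposition~\ref{estimate}. As $\kk$ is uncountable, there is a line in $H^-$ to which both Proposition~\ref{estimate}(ii) and Proposition~\ref{lift} apply. Let $\cC$ be the resulting lift.

\begin{proposition}\label{nef}
The class $\xi_m$ is nef on the geometric generic fiber of $\cC\times_\Lambda\cC$.
\end{proposition}

\begin{proof}
Suppose that $\xi_m\cdot D<0$ for some curve $D$. By \eqref{numbers}, the class $\xi_m-tD$ has positive square and positive degree for small $t>0$, so $\xi_m$ is big. Hence a multiple of $\xi_m-\eta\Delta$ is effective for some rational $\eta>0$. After adding Galois conjugates and taking a multiple, we have an effective divisor on the generic fiber in the class
\[
 n\,d^*L_m-\mu\Delta,\qquad\text{where }\ \mu=n(m+\eta)>mn+\tfrac3{16}m ,
\]
with integers $n$ and $\mu$. Add to its closure $\mu$ times the relative diagonal $\cD$. We obtain a line bundle $\cL$ of class $n\,d^*L_m$ on $\cC\times_\Lambda\cC$ and a section $\Psi$ that vanishes to order at least $\mu$ along $\cD$ and is non-zero on the special fiber. We will show that the leading form of $\Psi$ along $R$ contradicts Proposition~\ref{estimate}.

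\smallskip
(1) \emph{The affine bundle.}
Let $\cI$ be the ideal of the curve $\Delta\cup R$ of the special fiber. Near this curve, the pull-back of a local parameter of $E$ under the difference map $C\times C\to E$ is an equation for $\Delta+R$. Lift it locally to functions $\psi$ that vanish on $\cD$. Then $\cI=(\pi,\psi)$. Two such lifts differ by $\pi$ times a function that vanishes on $\cD$. So the quotients $y=\psi/\pi$ are the fiber coordinates of an affine line bundle over $\Delta\cup R$, and over $\Delta$ they all coincide.

The curve $R\cong C$ meets $\Delta$ transversely in the points $r_i$. Over $R$ the bundle is thus of the form $W_\kappa$. Dividing $\psi$ by a local equation of $\cD$ gives the equation of a local lift of $R$. Hence $\kappa$ is the obstruction to lifting $R$ modulo $\pi^2$, under the identification of the normal bundle of $R$ with $T_C=\cO_C(-\sum r_i)$. This is the obstruction to lifting $\sigma$, which up to sign is twice the anti-invariant part of the Kodaira-Spencer class. So $\kappa$ spans the chosen line.

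\smallskip
(2) \emph{The leading form.}
Let $l$ be the largest integer such that $\Psi$ is a section of $\cI^l\cL$. The sheaf $\cI^l/\cI^{l+1}$ is locally free on $\Delta\cup R$, with basis $\pi^{l-i}\psi^i=\pi^ly^i$ for $0\le i\le l$. So $\Psi/\pi^l$ defines a non-zero section of $\cL$ on the affine bundle over $\Delta\cup R$, of degree at most $l$ in $y$. Let $G$ be its restriction to $W_\kappa$.

If $G$ were zero, then the coefficients of the powers of $y$ over $\Delta$ would be sections of $\cL|_\Delta$ that vanish at the $r_i$. As $\cL|_\Delta$ has degree zero by \eqref{degrees}, they would vanish identically, which is impossible. So $G\ne0$. Again by \eqref{degrees}, the bundle $\cL|_R$ has degree $8n$. On the special fiber $\Psi$ vanishes to order at least $l$ along $R$, so Lemma~\ref{orderR} gives
\[
 \deg_yG\le l\le\tfrac14m^2n .
\]

(3) \emph{The multiplicities.}
At the point $(r_i,r_i)$ choose formal coordinates $x,z$ over $\Lambda$ such that $\cD=\{x=0\}$ and $\psi=xz$. Write $\Psi=\sum c_{ab}x^az^b$ with $c_{ab}\in\Lambda$. Every non-zero term satisfies
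\[
 a\ge\mu\qquad\text{and}\qquad\ord_\pi c_{ab}+\min(a,b)\ge l .
\]
We obtain $G$ by substituting $xz=\pi y$, dividing by $\pi^l$, and setting $\pi=z=0$. Only terms with $a\ge b$ survive, and they become multiples of $x^{a-b}y^b$, a monomial of total degree $a\ge\mu$. So $G$ has multiplicity at least $\mu$ at the four marked points. This contradicts Proposition~\ref{estimate}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{square}]
Fix a rational number $m$ with $4<m<8$. The generic fiber of $\cC$ and the endomorphism $\Pi$ are defined over a finitely generated field of characteristic zero, which we embed in $\C$. This gives a smooth complex plane quartic whose Jacobian belongs to $\cZ_{2p^2}$ and for which $\xi_m$ is nef. The family $\cZ_{2p^2}$ is irreducible by Lemma~\ref{orbit}. So its very general member is the Jacobian of a smooth plane quartic for which $\xi_m$ is nef. This holds simultaneously for the countably many values of $m$, and then for all $m\in[4,8]$ because the nef cone is closed. Lemma~\ref{involution} gives the other interval.
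\end{proof}

\section{The Seshadri function}\label{sec:function}

It remains to deal with the curves in $X$ that do not lie on the difference surface. By \eqref{classV} we can write
\begin{equation}\label{decomposition}
 L_w-w\cE\equiv\tfrac18\widetilde V+A_w,\qquad\text{where }\ A_w=L_w-\tfrac14\Theta-(w-\tfrac12)\cE .
\end{equation}
We show that $A_w$ is nef for large $p$ by letting the classes $\Pi^*\Theta$ converge to a transcendental class on a Jacobian of Picard number one. There we can apply the theorem of Demailly and P\u aun \cite{DP}: a real $(1,1)$-class $A$ on a complex projective manifold is K\"ahler if $A^{\dim Y}\cdot Y>0$ for every irreducible subvariety $Y$ of positive dimension. This theorem was applied to blow-ups of complex tori in \cite{EV}.

\begin{proposition}\label{outside}
If $p$ is a sufficiently large prime, then on the blow-up of a very general member of $\cZ_{2p^2}$ the class $A_w$ is nef for all $w\in[2,\frac52]$.
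\end{proposition}

\begin{proof}
Regard principally polarized abelian threefolds as complex structures $J$ on $\R^6/\Z^6$ that are compatible with the standard symplectic form. For a plane $P\subset\R^6$ on which the form is non-degenerate, let $\omega_P$ be the pull-back of the class of $\Theta$ under the symplectic projection onto $P$. If $J$ preserves $P$, then $\omega_P$ is a real $(1,1)$-class with eigenvalues $1,0,0$ relative to $\Theta$. If moreover $P$ is rational, then it is the tangent space of an elliptic curve, and $\omega_P=\Pi^*\Theta$. So the formula
\[
 A_w=M-t\cE,\qquad M=\tfrac34\Theta+\tfrac12(w^2-3)\,\omega_P,\qquad t=w-\tfrac12 ,
\]
extends the definition of $A_w$ to all pairs $(J,P)$ with $JP=P$.

\smallskip
(1) Let $J_0$ define the Jacobian $X_0$ of a smooth plane quartic, with Picard number one. Let $P_0$ be the plane spanned by the first basis vector $e_1$ and by $J_0e_1$. We claim that $A_w$ is K\"ahler for the pair $(J_0,P_0)$ and all $w\in[2,\frac52]$.

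The eigenvalues of $M$ are $\frac14(2w^2-3),\frac34,\frac34$. Their elementary symmetric functions are
\[
 \sigma_1=\tfrac14(2w^2+3),\qquad\sigma_2=\tfrac3{16}(4w^2-3),\qquad\sigma_3=\tfrac9{64}(2w^2-3),
\]
and we have $M\cdot\Theta^2=2\sigma_1$, $M^2\cdot\Theta=2\sigma_2$ and $M^3=6\sigma_3$. On our interval
\begin{equation}\label{three}
 \tfrac47\sigma_1>t,\qquad\sigma_2>t^2,\qquad6\sigma_3>t^3 .
\end{equation}
Indeed, the first inequality reads $4w^2-14w+13>0$ and the second reads $(w-2)^2<\frac34$. The function $6\sigma_3-t^3$ is concave on the interval, with the values $\frac{27}{32}$ and $\frac1{64}$ at the end points.

Since the Picard number is one, the class of every curve $\Gamma\subset X_0$ is proportional to $\Theta^2$ by the hard Lefschetz theorem. So \eqref{twelve} gives
\[
 A_w\cdot\widetilde\Gamma=\tfrac13\sigma_1\,\Theta\cdot\Gamma-t\mult_0\Gamma\ge\big(\tfrac13\sigma_1-\tfrac7{12}t\big)\,\Theta\cdot\Gamma .
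\]
For an irreducible surface $D\equiv n\Theta$, Lemma~\ref{divisors} gives
\[
 A_w^2\cdot\widetilde D=2n\sigma_2-t^2\mult_0D\ge2n(\sigma_2-t^2).
\]
Finally $A_w^3=6\sigma_3-t^3$. All three numbers are positive by \eqref{three}, and $A_w$ is positive on the subvarieties of $\cE$ because $t>0$. The claim follows from the theorem of Demailly and P\u aun.

\smallskip
(2) By Lemma~\ref{approximation} there are planes $P_p$, spanned by primitive sublattices of degree $2p^2$, that converge to $P_0$ as $p\to\infty$. The real symplectic group acts transitively on the non-degenerate planes. So it contains elements $g_p\to1$ with $g_pP_0=P_p$. The complex structures $J_p=g_pJ_0g_p^{-1}$ preserve $P_p$ and converge to $J_0$. Each of them defines a member of $\cZ_{2p^2}$.

In a smooth family of compact K\"ahler manifolds, the K\"ahler classes form an open subset of the bundle of real $(1,1)$-classes \cite{KS}. As the interval $[2,\frac52]$ is compact, it follows that for large $p$ all the classes $A_w$ are K\"ahler for the pair $(J_p,P_p)$. For rational $w$ they are rational classes, so they are nef on a very general member of $\cZ_{2p^2}$. The same then holds for all $w$ by continuity.
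\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $L\equiv aL_w$, where $w=\sqrt{3+2kb/a}$. The assumption on $a$ and $b$ says that $\frac{13}6\le w\le\frac52$, and we must show that $\eps(L_w)=w$.

By \eqref{numbers} we have $L_w^2\cdot V=4w^2$. As $\mult_0V=4$, the bound \eqref{upper} gives $\eps(L_w)\le w$.

Conversely, let $\Gamma$ be an irreducible curve in $\widetilde X$. If $\Gamma$ does not lie on $\widetilde V$, then $(L_w-w\cE)\cdot\Gamma\ge0$ by \eqref{decomposition} and Proposition~\ref{outside}. If it lies on $\widetilde V$, then it is the image of a curve in $C\times C$. The class $L_w-w\cE$ pulls back to $\xi_w$ there, so the same inequality follows from Theorem~\ref{square}. Thus $L_w-w\cE$ is nef, and $\eps(L_w)\ge w$.
\end{proof}

\section*{Appendix}
\renewcommand\thesection{A}
\setcounter{proposition}{0}

We prove here the two facts on lattices that were used above. Let $e_1,f_1,e_2,f_2,e_3,f_3$ be a symplectic basis of $\Z^6$. The \emph{degree} of a sublattice with basis $u,v$ is $|\langle u,v\rangle|$. The elliptic curves of degree $k$ in a principally polarized abelian threefold $\R^6/\Z^6$ correspond to the primitive sublattices of rank two and degree $k$ whose real span is a complex line.

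\begin{lemma}\label{orbit}
For $k\ge1$, the group $\mathrm{Sp}_6(\Z)$ acts transitively on the primitive sublattices of rank two and degree $k$. Consequently $\cZ_k$ is irreducible of dimension four.
\end{lemma}

\begin{proof}
An integral symplectic group acts transitively on primitive vectors. So we may assume that the sublattice has the basis $e_1,\ kf_1+je_2$, where $j$ is prime to $k$ by primitivity. The symplectic substitution $f_1\mapsto f_1+f_2$, $e_2\mapsto e_2-e_1$ turns it into the lattice with basis $e_1,\ kf_1+(je_2+kf_2)$. The vector in parentheses is primitive, so we can move it to $e_2$ while fixing $e_1$ and $f_1$. This proves transitivity.

The compatible complex structures that preserve a given non-degenerate plane form a product of the Siegel half spaces of genus one and two. This is a connected manifold of dimension four.
\end{proof}

\begin{lemma}\label{approximation}
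Let $P\subset\R^6$ be a non-degenerate plane that contains $e_1$. For the odd primes $p$ there are primitive sublattices of rank two and degree $2p^2$ whose real spans converge to $P$ as $p\to\infty$.
\end{lemma}

\begin{proof}
The plane $P$ is spanned by $e_1$ and $f_1+u$ for some real vector $u$ orthogonal to $e_1$ and $f_1$. Among any four consecutive integers one is prime to $2p$. So there is an integral vector $u_p$, orthogonal to $e_1$ and $f_1$ and at bounded distance from $2p^2u$, whose $e_2$-coordinate is prime to $2p$. The lattice with basis $e_1,\ 2p^2f_1+u_p$ is primitive of degree $2p^2$, and its span converges to $P$.
\end{proof}

\end{document}
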